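\documentclass[a4paper, reqno]{amsart}

\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}
\usepackage[hidelinks]{hyperref}

\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\epsilon}
\newcommand{\n}{\nabla}
\newcommand{\hn}{\hat\nabla}
\newcommand{\p}{\partial}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\mass}{\mathsf m}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\bE}{\mathbf E}
\newcommand{\bB}{\mathbf B}
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\Hess}{Hess}
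\DeclareMathOperator{\Res}{Res}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem{assumption}[thm]{Assumption}

\title[Stable Cauchy horizons]{Stable Cauchy horizons and the failure of strong cosmic censorship for the Einstein--Maxwell equations with positive cosmological constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Can a regular Cauchy horizon survive every small perturbation of the initial data?
We show that it can, for the four-dimensional Einstein--Maxwell equations with positive cosmological constant.
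For each finite $k$ we find a non-empty open set of smooth initial data on $S^1\times S^2$ whose maximal globally hyperbolic developments extend, in incompatible ways, as $C^k$ solutions of the field equations.
The data have no assumed symmetry, and no hypothesis on their evolution is made.
The $C^k$ formulation of the strong cosmic censorship conjecture is therefore false for this system, as predicted by Dias, Reall and Santos from linear and partly numerical computations.
The data lie near Reissner--Nordstr\"om--de~Sitter black holes whose three horizon radii almost coincide.
We prove that the spectral gap of these black holes, modulo gauge, is an arbitrarily large multiple of the surface gravity of the Cauchy horizon, and that non-linear perturbations decay at a corresponding rate.
An energy estimate with a universal growth exponent then carries the solution to the Cauchy horizon.
\end{abstract}

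\maketitle

\tableofcontents
\begin{sloppypar}

\section{Introduction}

The aim of this paper is to construct Cauchy horizons which persist, with any prescribed finite regularity, under \emph{all} small smooth perturbations of the initial data.
We work in four dimensions with the Einstein--Maxwell equations
\begin{equation}\label{eq: EM}
	\Ric-\Lambda g=2\mathcal T,\quad dF=0,\quad d{*F}=0,\qquad
	\mathcal T_{\mu\nu}:=F_{\mu\rho}F_\nu{}^\rho-\tfrac14 g_{\mu\nu}F_{\rho\varsigma}F^{\rho\varsigma},
\end{equation}
where $\Lambda>0$. Our results are the following.
\begin{enumerate}
	\item For every $k$, an open set of smooth initial data on a closed manifold has developments which extend non-uniquely as $C^k$ solutions of \eqref{eq: EM} (Theorem \ref{mainthm1} and Corollary \ref{cor: closed}).
	\item A black hole interior which converges at an exponential rate larger than $N(k)\kappa$ extends as a $C^k$ solution. Here $\kappa$ is the surface gravity of the limiting Cauchy horizon and $N(k)$ depends on $k$ alone (Theorem \ref{mainthm2}).
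	\item There are Reissner--Nordstr\"om--de~Sitter black holes whose spectral gap, modulo gauge, exceeds any given multiple of $\kappa$ (Theorem \ref{mainthm3}).
	\item Non-linear perturbations of these black holes converge to a Kerr--Newman--de~Sitter solution at a comparable rate (Theorem \ref{mainthm4}).
\end{enumerate}
Statement (1) is the main result. It follows from (2) and (4).

An \emph{initial data set} $(h,K,\bE,\bB)$ on a connected oriented $3$-manifold $\Sigma$ consists of a Riemannian metric, a symmetric $2$-tensor and two closed $2$-forms satisfying the Hamiltonian and momentum constraints of \eqref{eq: EM}.
The forms $\bE$ and $\bB$ prescribe the pullbacks of $*F$ and $F$.
Smooth data have a smooth maximal globally hyperbolic development $(M,g,F)$, see \cite{CBG69, CB09}.

\begin{definition}
Let $k\geq2$.
A \emph{$C^k$ extension} of $(M,g,F)$ is a connected smooth $4$-manifold, containing $M$ as a proper open subset, to which $g$ and $F$ extend as a $C^k$ Lorentzian metric and a $C^k$ two-form \emph{solving \eqref{eq: EM}}.
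Two extensions are \emph{incompatible} if they cannot be embedded in a third one by maps which preserve $g$ and $F$ and agree on $M$.
\end{definition}

The Reissner--Nordstr\"om--de~Sitter (RNdS) solution is
\begin{equation}\label{eq: RNdS}
	g=-f\,dt^2-2\theta\,dt\,dr+\frac{1-\theta^2}{f}\,dr^2+r^2\Omega,\quad F=Q\,\vol_\Omega,\quad
	f=1-\frac{2\mass}r+\frac{Q^2}{r^2}-\frac{\Lambda r^2}3,
\end{equation}
where $\Omega$ is the round metric on $S^2$.
It is \emph{subextremal} if $f$ has three simple positive zeros $r_-<r_+<r_c$. These are the radii of the Cauchy, event and cosmological horizons.
The function $\theta(r)$ fixes the time coordinate. We require $\theta(r_+)=-1$, $\theta(r_c)=1$ and $(1-\theta^2)/f>0$, and another such choice changes $t$ by a smooth function of $r$.
We consider \eqref{eq: RNdS} on $\R\times X$, where
\[
	X=[r_1,r_2]\times S^2,\qquad r_-<r_1<r_+,\quad r_2>r_c,
\]
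and identify $X$ with the spacelike hypersurface $\{t=0\}$.
The charge is taken to be magnetic for convenience. A duality rotation of $F$ transfers all results to electric charge.

\textbf{An open set of extendible developments.}

\begin{thm}[Stable Cauchy horizons]\label{mainthm1}
Let $\Lambda>0$ and $k\geq2$.
There are a subextremal RNdS solution, a hypersurface $X$ as above, an integer $s$ and a number $\varepsilon>0$ with the following property.
Assume that a smooth initial data set on $\Sigma$ is $\varepsilon$-close in $H^s$ to the RNdS data on an embedded copy of $X$ in $\Sigma$.
Then its maximal globally hyperbolic development has two incompatible $C^k$ extensions.
\end{thm}

\begin{cor}[Failure of strong cosmic censorship]\label{cor: closed}
Let $\Lambda>0$ and $k\geq2$.
In the space of all smooth initial data sets on $S^1\times S^2$, with the $C^\infty$ topology, those whose maximal globally hyperbolic development has two incompatible $C^k$ extensions form a set with non-empty interior.
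\end{cor}

\textbf{Extendibility given fast decay.}
Let $(g_b,F_b)$ denote the Kerr--Newman--de~Sitter (KNdS) family, where $b$ collects mass, angular momentum and charges.
In the subextremal case it again has horizon radii $r_-<r_+<r_c$.
We write $t$ for the Boyer--Lindquist time, modified by a function of $r$.
The Cauchy horizon is generated by a Killing field $\p_t+\varpi\p_\phi$, and $\kappa>0$ denotes the absolute value of its surface gravity.
For RNdS we have $\kappa=\abs{f'(r_-)}/2$.
Throughout, $u=O(e^{-\alpha t})$ means that $u$ and each of its derivatives, measured in a stationary Riemannian metric, are bounded by a multiple of $e^{-\alpha t}$ for large $t$.

\begin{thm}[Extendibility given fast decay]\label{mainthm2}
For each $k\geq2$ there is a number $N(k)$, depending only on $k$, with the following property.
Let $(g_b,F_b)$ be subextremal, let $I\Subset(r_-,r_+)$ be an open interval and let $r_0\in I$.
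Let $(M,g,F)$ be the maximal globally hyperbolic development of smooth data on $\Sigma$.
Assume that the future of $\Sigma$ contains a region $(T,\infty)\times I\times S^2$, with $r$ decreasing to the future, on which
\[
	(g,F)=(g_b,F_b)+O(e^{-\alpha t}),\qquad \alpha>N(k)\kappa .
\]
Assume also that $S:=\{r=r_0\}$ is acausal in $M$ and that its points leave every compact subset of $M$ as $t\to\infty$.
Then $(M,g,F)$ has two incompatible $C^k$ extensions.
\end{thm}

\textbf{A spectral gap much larger than the surface gravity.}
To apply Theorem \ref{mainthm2}, we need black holes for which $\alpha/\kappa$ is large.

\begin{assumption}\label{as: parameters}
Let $b_0$ denote the RNdS solution with
\[
	r_-=1-\eta\delta,\qquad r_+=1,\qquad r_c=1+\delta .
\]
Here $0<\eta\leq\eta_0$, with the absolute constant $\eta_0$ from Example \ref{ex: triple}, and $\delta>0$ is sufficiently small depending on $\eta$.
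\end{assumption}

\noindent
The radii determine $\mass$, $Q^2$ and $\Lambda$. Any other positive $\Lambda$ is reached by the scaling $(g,F,\Lambda)\mapsto(a^2g,aF,a^{-2}\Lambda)$.
We will see that
\begin{equation}\label{eq: kappa}
	\kappa<\eta\delta^2 .
\end{equation}
A linearised solution is written as $(\dot g,A)$, where $dA$ is the variation of $F$.
It is a \emph{mode} of frequency $\sigma$ if it is smooth on $\R\times X$ and equal to $e^{-i\sigma t}$ times a stationary field.
It is \emph{pure gauge} if it equals
\begin{equation}\label{eq: D}
	D(\xi,\chi):=(\cL_\xi g,\ \iota_\xi F+d\chi)
\end{equation}
for a smooth vector field $\xi$ and a smooth function $\chi$ with the same time dependence.

\begin{thm}[The spectral gap]\label{mainthm3}
Under Assumption \ref{as: parameters}, every mode solution of the linearisation of \eqref{eq: EM} at $b_0$ with
\[
	-\delta^2/9\leq\Im\sigma<0,
\]
which involves only finitely many spherical harmonics, is pure gauge.
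\end{thm}

\textbf{Fast decay for the non-linear equations.}
We build on the following theorem. In it, the KNdS solutions with $b$ near $b_0$ are regarded as a smooth family of stationary solutions on $\R\times X$.

\begin{thm}[Hintz {\cite[Thm.\ 1.1 and Sec.\ 9]{Hin18}}]\label{thm: Hintz}
Given a subextremal RNdS solution $b_0$, there are $X$, $\theta$, an integer $s$ and $\alpha_0>0$ with the following property.
Smooth data on $X$ which are sufficiently close in $H^s$ to those of $b_0$ are attained by a smooth solution of \eqref{eq: EM} on $[0,\infty)\times X$ such that
\[
	(g,F)=(g_b,F_b)+O(e^{-\alpha_0t})
\]
for some $b$. As the data tend to those of $b_0$, we have $b\to b_0$ and $g\to g_{b_0}$ uniformly.
\end{thm}

\noindent
The rate $\alpha_0$ is not explicit, and \cite[Rmk.\ 1.2]{Hin18} identifies a bound on it as necessary for the study of strong cosmic censorship.
We obtain an explicit rate after a change of coordinates.

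\begin{thm}[Fast decay]\label{mainthm4}
Under Assumption \ref{as: parameters}, let $X'=[r_1',r_2']\times S^2$ with $r_1<r_1'<r_+$ and $r_c<r_2'<r_2$.
If the data in Theorem \ref{thm: Hintz} are close enough to those of $b_0$, then there is an embedding $\Phi:[T,\infty)\times X'\to[0,\infty)\times X$, which differs from the inclusion by $O(e^{-\beta t})$ for some $\beta>0$, such that
\[
	\Phi^*(g,F)=(g_b,F_b)+O(e^{-\delta^2t/10}).
\]
\end{thm}

\noindent
By \eqref{eq: kappa}, the ratio of this rate to $\kappa$ exceeds $1/(10\eta)$, and $\eta$ is at our disposal.

\textbf{Relation to the strong cosmic censorship conjecture.}
The $C^k$ formulation of Penrose's conjecture asserts that generic smooth data on a closed manifold, for vacuum or for a reasonable matter model, have a maximal globally hyperbolic development which is inextendible as a $C^k$ Lorentzian manifold.
A generic set is in particular dense.
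Corollary \ref{cor: closed} thus disproves this formulation for the system \eqref{eq: EM}, for every finite $k$.
This includes the classical case $k=2$, and hence also Christodoulou's formulation with square integrable Christoffel symbols.

Moncrief and Isenberg \cite{MI83} proposed to approach the conjecture by showing that a Cauchy horizon forces the spacetime to be special.
For \emph{compact} non-degenerate horizons in smooth vacuum spacetimes this has been achieved.
Petersen's theory of wave equations at such horizons \cite{Pet18}, together with \cite{PR18, Pet19, RB20, GM21}, produces a Killing field.
Our horizons are not compact, although the Cauchy hypersurface may be, and they impose no condition on nearby data.
The paper \cite{Pet18} is nevertheless our starting point.
Its energy estimate loses a fixed power of the distance to the horizon, and this loss is paid for by an approximate solution of high order.
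We pay for a similar loss with the decay coming from the black hole exterior.
Using fast exponential decay to overcome a blue-shift is also the mechanism of \cite{DHR13}.

The stability of the RNdS Cauchy horizon has long been debated in the physics literature, see \cite{MM90, BMM98}.
Cardoso, Costa, Destounis, Hintz and Jansen \cite{CCDHJ18} found numerically that scalar waves on near-extremal backgrounds have finite energy at the horizon.
The work closest to ours is that of Dias, Reall and Santos \cite{DRS18}.
They studied the linearised Einstein--Maxwell equations by numerical and asymptotic methods, and concluded that large near-extremal black holes should violate the $C^k$ formulation for any given $k$.
The statement we prove, and the region of parameters in which to look for it, are their predictions.
Recent numerical results with rotation are in \cite{SGC26}.

On the rigorous side, Hintz and Vasy \cite{HV17} bounded the regularity of linear waves at the Cauchy horizon from below in terms of $\alpha/\kappa$, and Hintz \cite{Hin25} located the slowly damped Klein--Gordon modes of near-extremal RNdS black holes.
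Costa, Gir\~ao, Nat\'ario and Silva \cite{CGNS17} obtained non-linear extensions in spherical symmetry, with the decay along the event horizon as a hypothesis.
Without symmetry, Dafermos and Luk \cite{DL17} proved the $C^0$ stability of the Kerr Cauchy horizon.
For higher regularity, the results near Kerr point in the opposite direction to ours, see \cite{LS26, Gur26, OAI26}.
To our knowledge, Corollary \ref{cor: closed} is the first proof that an open set of Einstein--Maxwell data on a closed manifold has $C^2$ extendible developments.

Besides Theorem \ref{thm: Hintz} and classical local theory, our only substantial input is the microlocal theory of stationary wave operators, which we quote as Theorem \ref{thm: linear}.
No numerical computation enters the proofs.

Section \ref{sec: Remarks} describes the black holes we use and the limits of our results.
The energy estimate is the subject of Section \ref{sec: Energy}.
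Theorems \ref{mainthm2}, \ref{mainthm3} and \ref{mainthm4} are proven in Sections \ref{sec: extension}, \ref{sec: gap} and \ref{sec: decay}, and Theorem \ref{mainthm1} is deduced in Section \ref{sec: final}.

\section{Examples and remarks}\label{sec: Remarks}

It is useful to allow a slightly larger class of metrics than \eqref{eq: RNdS}.

\begin{definition}\label{def: model}
A \emph{model metric} on $\R\times X$ has the form \eqref{eq: RNdS} with $r^2\Omega$ replaced by $\rho(r)^2\Omega$, where $\rho>0$ and $f$ are smooth functions with the following properties.
The function $f$ has exactly two zeros $r_+<r_c$ in $[r_1,r_2]$, they are interior and simple, and $f>0$ between them.
The function $V:=f/\rho^2$ has exactly one critical point $r_p$ in $(r_+,r_c)$, and $V''(r_p)<0$.
We then put
\[
	\nu:=\Big(-\frac{f^2V''}{2V}\Big)^{1/2}\Big|_{r=r_p}.
\]
\end{definition}

\noindent
A null geodesic with energy $E$ and angular momentum $l$ satisfies $\dot r^2=E^2-l^2V$.
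Hence, apart from the horizon generators, only the geodesics in $\{r=r_p\}$ are trapped.
Their stable and unstable manifolds are given by $\dot r=\mp l\operatorname{sgn}(r-r_p)(V(r_p)-V)^{1/2}$.
These are smooth and transversal, and $\nu$ is the normal expansion rate with respect to $t$.

\begin{example}[RNdS near a triple zero]\label{ex: triple}
With the radii of Assumption \ref{as: parameters}, we have
\[
	f=-\frac{\Lambda}{3r^2}(r-r_-)(r-r_+)(r-r_c)(r+r_-+r_++r_c).
\]
Comparing coefficients with \eqref{eq: RNdS} gives
\begin{equation}\label{eq: limits}
	\Lambda\to\tfrac12,\qquad Q^2\to\tfrac12,\qquad \mass\to\tfrac23\qquad\text{as }\delta\to0 .
\end{equation}
Put $r=1+\delta z$ and $f=\delta^3f_\delta(z)$. Then, smoothly on bounded intervals,
\begin{equation}\label{eq: f0}
	f_\delta\to f_0:=\tfrac23\,z(1-z)(z+\eta).
\end{equation}
The cubic $f_0$ has exactly one critical point in $(0,1)$, a non-degenerate maximum.
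Let $\nu_0^2$ be the value of $-f_0f_0''/2$ there.
For $\eta=0$ the maximum lies at $z=2/3$, and $\nu_0^2=16/243>1/16$.
We fix $\eta_0\in(0,1]$ such that $\nu_0>1/4$ for all $\eta\leq\eta_0$.
For small $\delta$, the RNdS metric is then a model metric with
\begin{equation}\label{eq: nu}
	\nu=\delta^2(\nu_0+o(1))>\delta^2/4,\qquad \kappa=\delta^2\big(\tfrac13\eta(1+\eta)+o(1)\big)<\eta\delta^2 .
\end{equation}
\end{example}

\begin{example}[Data on $S^1\times S^2$]\label{ex: closed}
The field $\p_t$ is spacelike near both ends of $X$.
We can therefore prolong $X$, as a spherically symmetric spacelike hypersurface in RNdS, until each end coincides with a piece of a cylinder $\{r=\mathrm{const}\}$.
The data on such a cylinder are invariant under reflection of its axis.
Doubling gives a smooth initial data set on $S^1\times S^2$ which contains $X$.
Hence Corollary \ref{cor: closed} follows from Theorem \ref{mainthm1}.
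\end{example}

\begin{remark}[The origin of the gap]
In Example \ref{ex: triple}, the $(t,r)$-plane varies on the length scale $\delta^{-1/2}$, while the spheres have radius close to $1$.
We will find that each radiative degree of freedom is a Klein--Gordon field on this plane, with mass bounded away from zero.
For small $\delta$, \emph{every} spherical harmonic is thus in the high frequency regime, where the decay rate is governed by $\nu$.
The spherically symmetric part of a massless scalar field is not, and it has a mode near $-i\kappa$, see \cite{CCDHJ18}.
For \eqref{eq: EM}, Birkhoff's theorem excludes such a mode.
\end{remark}

\begin{remark}[What is not claimed]
Our black holes depend on $k$, and we make no assertion about $C^\infty$ extensions.
The smoothness of the data is used, so there is no conflict with the instability for rough data found in \cite{DSR18}.
Both $\Lambda>0$ and $Q\neq0$ are needed for a triple zero of $f$, and we say nothing about vacuum or about $\Lambda=0$.
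\end{remark}

\begin{remark}[Embedding developments]\label{rmk: embedding}
We use the maximality of $M$ in the following standard form.
If $S\subset M$ is an acausal spacelike hypersurface, then each globally hyperbolic development of the data induced on $S$ embeds in $M$, with causally convex image, by a map fixing $S$.
For open subsets of a Cauchy hypersurface, this follows from \cite{CBG69}.
The general case follows by exhaustion, since a compact acausal spacelike hypersurface with boundary is contained in a spacelike Cauchy hypersurface \cite{BS06}.
\end{remark}

\section{An energy estimate close to the Cauchy horizon}\label{sec: Energy}

Fix a subextremal KNdS solution.
The growth exponent in our estimate, measured in units of $\kappa$, must be independent of this solution.
We achieve this by magnifying a thin collar of the horizon.

\subsection{The Misner metric as a scaling limit}

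The black hole interior $\{r_-<r<r_+\}$ extends smoothly across two Killing horizons $\{r=r_-\}$.
We use the one on which $\p_w:=\p_t+\varpi\p_\phi$ is past directed.
In Gaussian null coordinates $(w,x,\omega)\in\R\times(-x_0,x_0)\times S^2$, where $x>0$ is the interior, we have
\[
	g_b=x\,\psi\,dw^2-2\,dw\,dx+2x\,dw\,\beta+\gamma,\qquad \psi|_{x=0}=2\kappa .
\]
Here $\psi$, $\beta$ and $\gamma$ are an $x$-dependent function, one-form and metric on $S^2$.
Since $\Ric(\p_w,\p_w)=0$ on the horizon, \eqref{eq: EM} shows that $F_b(\p_w,\cdot)$ vanishes on $TS^2$ at $x=0$.

For $\e>0$, define $y$ and $\tau$ by
\[
	x=\kappa\e^2y,\qquad \tau=\kappa w+y/2,
\]
and replace $(g_b,F_b,\Lambda)$ by $(\e^{-2}g_b,\e^{-1}F_b,\e^2\Lambda)$, keeping the notation.
We measure tensors with the Riemannian metric $d\tau^2+dy^2+\e^{-2}\gamma|_{x=0}$ and denote its connection by $\hn$.
Each angular index and each angular derivative now contributes a factor $\e$.
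Thus, on $\abs y\leq2$ and with any fixed number of derivatives,
\begin{equation}\label{eq: Misner}
	g_b=2y\,d(\kappa w)^2-2\,d(\kappa w)\,dy+\e^{-2}\gamma|_{x=0}+O(\e),\qquad F_b=O(\e).
\end{equation}
As $\e\to0$, the geometry converges near each point to the product of the Misner metric with a Euclidean plane, \emph{whichever KNdS solution we began with}.
In the limit,
\begin{equation}\label{eq: inverse}
	g^{\tau\tau}=-1-y/2,\qquad g^{\tau y}=-1-y,\qquad g^{yy}=-2y,\qquad g_{\tau\tau}=2y .
\end{equation}
The last two components vanish at $y=0$ for every $\e$.
Therefore the following holds on $\abs y\leq3/2$ for small $\e$.
The function $\tau$ has timelike gradient and \emph{decreases} to the future.
The same is true of $y$ where $y>0$.
The field $\p_\tau$ is timelike where $y<0$.

\subsection{Stating the energy estimate}\label{sec: reduced}

For $u=(\dot g,A)$, put $g=g_b+\dot g$ and $F=F_b+dA$, and consider the gauge conditions
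\begin{equation}\label{eq: gauge}
	\tr_g(\n^g-\n^{g_b})=0,\qquad \tr_g\n^{g_b}A=0 .
\end{equation}
They reduce \eqref{eq: EM} to a quasilinear wave system, which in the collar reads
\[
	\cP(u):=-g^{\mu\nu}\hn_\mu\hn_\nu u+\mathcal N(u,\hn u)=0,\qquad \mathcal N(0,0)=0 .
\]
We recall two classical facts, see \cite[Ch.\ VI]{CB09}.
On a spacelike hypersurface, \eqref{eq: gauge} can be solved algebraically for the transversal derivatives of the lapse, the shift and the normal component of $A$, without changing $(h,K,\bE,\bB)$.
If the constraints also hold there, then a solution of the reduced system satisfies \eqref{eq: gauge} and \eqref{eq: EM} on the domain of dependence.

Fix once and for all a smooth non-decreasing function $\vartheta:\R\to[-3/2,3/2]$, equal to the identity on $[-1,1]$ and locally constant outside $[-2,2]$.
Replacing $y$ by $\vartheta(y)$ in the coefficients defines $\cP$ for all $y\in\R$, without changing it for $\abs y\leq1$.
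With Sobolev norms on $\R\times S^2$, we put
\[
	\norm v_{(m)}(\tau):=\norm{v(\tau,\cdot)}_{H^{m+1}}+\norm{\p_\tau v(\tau,\cdot)}_{H^m}.
\]

\begin{thm}\label{thm: Energy}
For each $m\geq3$ there is a number $N_m$, depending only on $m$, with the following property.
For every subextremal KNdS solution and every sufficiently small $\e$, there are $c,C>0$ such that
\[
	\norm v_{(m)}(\tau_1)\leq Ce^{N_m(\tau_2-\tau_1)}\norm v_{(m)}(\tau_2)
	+C\int_{\tau_1}^{\tau_2}e^{N_m(\tau-\tau_1)}\norm{\cP(u_0+v)-\cP(u_0)}_{H^m}d\tau .
\]
Here $u_0$ and $v$ are any smooth compactly supported fields on $[\tau_1,\tau_2]\times\R\times S^2$ such that $u_0$ is supported in $\abs y\leq1$, $\norm{u_0}_{C^{m+2}}\leq c$ and $\norm v_{(m)}\leq c$.
\end{thm}

\subsection{Proof of the energy estimate}

\begin{proof}[Proof of Theorem \ref{thm: Energy}]
Let $g$ be the metric belonging to $u_0+v$, and let $\mathcal N_1$ be the linear part of $\mathcal N$. Then
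\begin{equation}\label{eq: split}
	\cP(u_0+v)-\cP(u_0)=-g^{\mu\nu}\hn_\mu\hn_\nu v+\mathcal N_1(v,\hn v)+\mathcal R .
\end{equation}
Each term of $\mathcal R$ contains a factor $v$ or $\hn v$, and a further factor among $v$, $\hn v$, $u_0$, $\hn u_0$, $\hn^2u_0$.
Since $H^m$ is an algebra, $\norm{\mathcal R}_{H^m}\leq Cc\norm v_{(m)}$, where $C$ may depend on the background and on $\e$.

By \eqref{eq: Misner}, for small $\e$ the $C^{m+1}$ norms of $g_b$, $g_b^{-1}$, $1/g_b^{\tau\tau}$, the curvature of $\hn$ and the coefficients of $\mathcal N_1$ are bounded in terms of $m$ alone.
Let $\mathbf n$ be the $g$-unit normal of the level sets of $\tau$, let $\bar\n$ be the spatial part of $\hn$, and put
\[
	\mathcal E(\tau):=\sum_{j\leq m}\int\Big(|\hn_{\mathbf n}\bar\n^jv|^2+|\bar\n(\bar\n^jv)|_g^2+|\bar\n^jv|^2\Big)\,d\mu_g .
\]
In the middle term, the outermost index is contracted with the metric induced by $g$.
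For small $c$, the ratio of $\mathcal E$ to $\norm v_{(m)}^2$ is bounded above and below in terms of $m$ alone.

Divide \eqref{eq: split} by $g^{\tau\tau}$, so that commuting with $\bar\n^j$ creates no second $\tau$-derivatives.
Apply $\bar\n^j$, multiply by $g^{\tau\tau}\hn_{\mathbf n}\bar\n^jv$ and integrate by parts.
The terms containing only background coefficients are bounded by $C_m\mathcal E$, where $C_m$ depends only on $m$.
Every other error term contains $\mathcal R$, or $g-g_b$ or one of its derivatives. It is bounded by $Cc\,\mathcal E$, by the Sobolev and Moser inequalities. Hence
\[
	\abs{\mathcal E'}\leq(C_m+Cc)\,\mathcal E+C\,\mathcal E^{1/2}\norm{\cP(u_0+v)-\cP(u_0)}_{H^m}.
\]
Choose $c$ with $Cc\leq1$, put $N_m:=(C_m+1)/2$ and apply Gr\"onwall's inequality.
\end{proof}

\section{Proof of extendibility given fast decay}\label{sec: extension}

In this section we prove Theorem \ref{mainthm2}.
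We first solve the reduced system on a region which reaches beyond the horizon.
Beyond the horizon this solution need not satisfy \eqref{eq: EM}, and we then repair it near one point.

Put $m:=k+7$, assume $\alpha>N_m\kappa$, and fix $\e$ as in Theorem \ref{thm: Energy}.
We have $F=F_b+dA$ with
\begin{equation}\label{eq: potential}
	A:=-\int_t^\infty\iota_{\p_t}(F-F_b)\,dt'=O(e^{-\alpha t}).
\end{equation}
Extend the coordinate $w$ smoothly to the KNdS interior, keeping $\p_ww=1$.
On compact $r$-intervals in the interior, $w-t$ is bounded, and $O(e^{-\alpha t})$ means the same as $O(e^{-\alpha w})$.
Fix $r_0'\in(r_0,r_+)$, and let $\cO$ be the open region between $\{y=-3/4\}$ and $\{r=r_0'\}$ on which $w>w_0$.
We replace $S$ by $S\cap\cO$.

\begin{lemma}[The reduced solution]\label{le: reduced}
For large $w_0$, the reduced system has a $C^{k+5}$ solution $u$ on $\cO$ which tends to zero in $C^{k+5}$ as $w\to\infty$, and whose Cauchy data on $S$ are smooth, satisfy \eqref{eq: gauge} and induce the same initial data set as $M$.
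\end{lemma}

\begin{proof}
Solving \eqref{eq: gauge} on $S$ gives Cauchy data of size $O(e^{-\alpha t})$.
On a compact $r$-interval in $(r_-,r_+)$, the function $r$ is a time function and the background is invariant under $\p_t$.
The solution near $t=t_1$ depends only on the data on $\abs{t-t_1}\leq C$.
Cauchy stability of the zero solution, applied to these pieces, therefore gives a smooth solution $u_1=O(e^{-\alpha t})$ between $\{r=r_0'\}$ and $\{y=1/8\}$ for large $w$.

Let $u_0:=\chi(y)u_1$, where $\chi$ is supported in $(1/4,1)$ and equals $1$ on $[3/8,7/8]$.
Let $\mathcal F$ equal $\cP(u_0)$ for $y\leq1/2$ and zero for $y\geq1/2$.
Then $\mathcal F$ is smooth and supported in $1/4\leq y\leq3/8$, and $\mathcal F=O(e^{-\alpha\tau/\kappa})$.
For large integers $j$, we solve
\[
	\cP(u_0+v_j)-\cP(u_0)=-\mathcal F,\qquad v_j=\p_\tau v_j=0\ \text{ at }\tau=j,
\]
in the direction of decreasing $\tau$. This is the limiting procedure of \cite[Sec.\ 4]{Pet18}.
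As long as $\tau_1$ is large and $\norm{v_j}_{(m)}\leq c$ on $[\tau_1,j]$, Theorem \ref{thm: Energy} gives
\[
	\norm{v_j}_{(m)}(\tau_1)\leq C\int_{\tau_1}^\infty e^{N_m(\tau-\tau_1)}e^{-\alpha\tau/\kappa}\,d\tau\leq C'e^{-\alpha\tau_1/\kappa},
\]
because $\alpha/\kappa>N_m$. The constant $C'$ is independent of $j$.
Choose $T_0$ large with $C'e^{-\alpha T_0/\kappa}<c/2$.
By continuity and the continuation criterion for quasilinear wave equations, $v_j$ exists and obeys this bound on $[T_0,j]$.
Since $y$ decreases to the future where $y\geq1/4$, we have $v_j=0$ for $y\geq3/8$.

The Sobolev inequality and the equation give the same bound for the spacetime $C^{m-1}$ norm.
Hence a subsequence converges in $C^{m-2}_{\mathrm{loc}}$ to a solution $v$.
The field $u_0+v$ solves the reduced system on $\abs y<3/4$, and it agrees with $u_1$ for $3/8\leq y<3/4$. Together they define $u$.
\end{proof}

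Equip $\cO$ with the fields $(g,F)$ given by $u$.
For large $w_0$, the hypersurface $S$ is closed, spacelike and separating in $\cO$, hence acausal.
Let $\cD\subset\cO$ be its domain of dependence and $\cH$ its future Cauchy horizon.
On $\cD$, the solution is smooth by propagation of regularity, and it satisfies \eqref{eq: gauge} and \eqref{eq: EM}.
By Remark \ref{rmk: embedding}, we may also regard $\cD$ as an open subset of $M$.

\begin{lemma}[The perturbed horizon]\label{le: horizon}
The collar $\abs y<3/4$ contains points $p\in\cH$ with $\tau(p)$ arbitrarily large. If $\tau(p)$ is large, then:
\begin{enumerate}
	\item Near $p$ we have $\cD=\{y>\varphi(\tau,\omega)\}$, where the Lipschitz constant of $\varphi$ tends to zero as $\tau(p)\to\infty$.
	\item A sequence in $\cD$ which converges to $p$ in $\cO$ has no accumulation point in $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $y_0>0$ and let $\tau$ be large.
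Where $y\geq y_0$, the covector $dy$ is uniformly timelike, so every past inextendible causal curve starting there reaches $S$.
Where $y\leq-y_0$, the integral curves of $\p_\tau$ are timelike and past inextendible, and they miss $S$.
So $\cH$ meets all level sets with large $\tau$, and $y\to0$ on $\cH$ as $\tau\to\infty$.

By \cite[Prop.\ 14.53]{ON83}, $\cH$ is an achronal hypersurface, and each of its points is the future endpoint of a past inextendible null geodesic in $\cH$.
Along this generator $\tau\to\infty$.
Consider generators whose endpoints have $\tau\to\infty$, and translate them back in $\tau$.
Any limit is a null geodesic of $g_b$ contained in $\{y=0\}$, and is thus tangent to $\p_\tau$.
At a point where $\cH$ is differentiable, its tangent plane is the orthogonal complement of the generator.
These planes therefore converge uniformly to $\ker dy$.
In a chart with a timelike axis, $\cH$ is the graph of a Lipschitz function, and we have just bounded the differential of that function almost everywhere.
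It follows that all chords of $\cH$ near $p$ are nearly parallel to $\ker dy$. This proves (1).

Follow the generator from $p$ to a point with very large $\tau$, and continue along a past inextendible timelike curve.
This curve meets $S$ at a point $p'$.
Along it, $\tau$ increases in the collar and $w$ changes by a bounded amount outside the collar.
Hence $I^-(p)$ contains points $p'\in S$ with arbitrarily large $t$.
Suppose that $p_j\in\cD$ converges to $p$ in $\cO$ and to $q$ in $M$, and choose $q'\in I^+(q)$.
Each $p'$ is joined to $p_j$ by a timelike curve in $\cD$ when $j$ is large.
So all the points $p'$ lie in the compact set $J^-(q')\cap J^+(\Sigma)\subset M$.
This contradicts the hypothesis on $S$ and proves (2).
\end{proof}

The next lemma uses solution operators with conic support, an idea we take from Mao and Tao \cite{MT22}.

\begin{lemma}[Extending solutions of the constraints]\label{le: constraints}
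Let $s\geq3$ and $Z=\{x_1\geq\varphi(x')\}\subset\R^3$, where $\varphi(0)=0$ and $\varphi$ has Lipschitz constant at most $1/2$.
Let $h\in C^{s+1}$ and $K,\bE,\bB\in C^s$ be defined near $0$, with $h(0)$ Euclidean and $d\bB=0$. Assume that the constraints hold outside $Z$.
Then there is a correction of $(h,K,\bE)$ in $H^{s+1}\times H^s\times H^s$, supported in $Z$, after which the constraints hold near $0$.

If the constraints already hold near $0$, and $\bB$ is replaced by $\bB+\mu\bB'$ with $\bB'\in H^s$ closed and supported in $Z$, then such a correction exists for small $\mu$ and has size $O(\mu)$.
The neighbourhood does not depend on $\bB'$ or $\mu$.
\end{lemma}

\begin{proof}
After scaling, we may assume that $\Lambda$ is small and that the data are close to the Euclidean data $(h_0,0,0,0)$ on the ball of radius $10$.
Put $\mathcal K:=\{x_1\geq\abs{x'}\}$ and $U:=\{x_1<1-\abs{x'}\}$.
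Then $Z+\mathcal K\subset Z$, $U-\mathcal K\subset U$, and $U\cap Z$ lies in the ball of radius $3$.
Let $H^l_Z$ be the space of functions in $H^l(U)$ which vanish outside $Z$.

Choose $\chi\in C^\infty(S^2)$ with support in $\mathcal K$ and integral $1$, and let $V^i$ be convolution with $\chi(x/\abs x)\,x^i/\abs x^3$.
These operators have order $-1$, they commute with derivatives and with each other, and $\p_iV^i=\mathrm{id}$.
By the inclusions above, they define bounded maps $H^l_Z\to H^{l+1}_Z$.

The linearised constraints at the Euclidean data are $\p_i\p_j(\dot h-h_0\tr\dot h)^{ij}$, $\p_i(\dot K-h_0\tr\dot K)^{ij}$ and $\p_i\dot{\bE}^i$.
Both trace modifications are invertible, and
\[
	\p_i\p_j(V^iV^j\phi)=\phi,\qquad \p_i\big(V^i\phi^j+V^j\phi^i-V^iV^j\p_l\phi^l\big)=\phi^j,\qquad \p_i(V^i\phi)=\phi .
\]
This gives a bounded right inverse $R:H^{s-1}_Z\to H^{s+1}_Z\times H^s_Z\times H^s_Z$.
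After the correction $R\phi$, the constraints take the form $\mathcal C+\phi+\mathcal Q(\phi)=0$ in $H_Z^{s-1}$.
Here $\mathcal C$ is the original error, which is small, $\mathcal Q(0)=0$, and $\mathcal Q$ has Lipschitz constant at most $1/2$ on a fixed small ball.
The contraction principle gives a solution with $\norm\phi\leq2\norm{\mathcal C}$.
In the second statement we have $\mathcal C=O(\mu)$.
\end{proof}

\begin{proof}[Finishing the proof of Theorem \ref{mainthm2}]
Choose $p\in\cH$ with $\tau(p)$ large, and put $S_p:=\{\tau=\tau(p)\}$.
By Lemma \ref{le: horizon}(1), in a suitable chart Lemma \ref{le: constraints} applies to the data induced on $S_p$, with $Z=S_p\setminus\cD$ and $s=k+3$.
Keep the lapse, the shift and $A$ on $S_p$, and complete the corrected data to Cauchy data satisfying \eqref{eq: gauge}.
On $S_p\cap\cD$, these are the Cauchy data of $u$.
Local existence in $H^{s+1}\times H^s$ gives a solution $u'\in C^{k+2}$ near $p$, which satisfies \eqref{eq: gauge} and \eqref{eq: EM}.
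Past directed causal curves in the collar do not leave $\cD$.
By local uniqueness, $u'=u$ on $\cD\cap\{\tau<\tau(p)\}$ near $p$.

Let $\cV\subset\{\tau<\tau(p)\}$ be a small ball around a point of $\cH$ near $p$, equipped with $u'$.
Glue $\cV$ to $M$ along $\cV\cap\cD$.
By Lemma \ref{le: horizon}(2), the result is Hausdorff. It is a $C^k$ extension.

It remains to find two incompatible extensions.
Put $N(k):=N_{k+10}$, and carry out the construction above with $k+3$ in place of $k$.
This gives a first extension, with $u'\in C^{k+5}(\cV)$.
Let now $p\in\cH\cap\cV$, and define $S_p$, $Z$ and $s=k+3$ as before.
Choose a short geodesic near $p$, transversal to the level sets of $\tau$, from a point $o\in\cD\cap\{\tau<\tau(p)\}$ to an interior point $q$ of $Z$.
Choose a one-form $A'\in H^{s+1}$ on $S_p$, supported in $Z$, such that $\bB':=dA'$ is not of class $H^{s+1}$ in any neighbourhood of $q$.
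Add $\mu A'$ to the potential.
The second part of Lemma \ref{le: constraints} and Cauchy stability give solutions $(g_\mu,F_\mu)$ on a fixed neighbourhood of $p$, with $g_\mu\to g_0$ in $C^{k+1}$ as $\mu\to0$. Here $(g_0,F_0)$ is the first extension.
Glue to $M$ the part of this neighbourhood where $\tau<\tau(p)$, together with a small ball around $q$ disjoint from $\cD$.
This gives a second $C^k$ extension.

Suppose that both extensions embed in a third one.
For small $\mu$, the point $q$ is the endpoint of a $g_\mu$-geodesic from $o$, and the $g_0$-geodesic with the same initial velocity exists equally long in $\cV$.
The two geodesics have the same image in the third extension.
So there is a local diffeomorphism $\phi$ near $q$ with $\phi^*(g_0,F_0)=(g_\mu,F_\mu)$.
As an isometry, it satisfies
\[
	\p_a\p_b\phi^c=\Gamma^d_{ab}(g_\mu)\,\p_d\phi^c-\big(\Gamma^c_{de}(g_0)\circ\phi\big)\,\p_a\phi^d\p_b\phi^e .
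\]
The Christoffel symbols of $g_\mu$ are of class $H^s$ on $S_p$.
Taking $\p_a$ tangent to $S_p$, we obtain inductively that $d\phi|_{S_p}\in H^{s+1}$.
Since $F_0\in C^{s+1}$, the pullback $\bB+\mu\bB'$ of $F_\mu$ to $S_p$ is of class $H^{s+1}$ near $q$.
For $\mu\neq0$, this contradicts the choice of $\bB'$.
\end{proof}

\section{Proof of the spectral gap}\label{sec: gap}

The goal of this section is Theorem \ref{mainthm3}.
We reduce the linearised equations to scalar equations, and then realise all of these as high frequency sectors of wave equations close to one fixed spacetime.

\subsection{Stationary wave operators}

A \emph{wave operator} on a tensor bundle is an operator of the form $P=\n^*\n+B(\n)+C$, with homomorphism fields $B$ and $C$.
A section $v$ along an affinely parametrised null geodesic $\gamma$ is called \emph{$P$-parallel} if
\[
	2\n_{\dot\gamma}v=B(g(\dot\gamma,\cdot)\otimes v).
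\]
Up to the usual scalar factor, this is the transport equation of geometric optics.
For a model metric, we say that $P$ has \emph{polynomial transport} if $P$-parallel sections along the null geodesics in $\{r=r_p\}$ satisfy $\abs{v(t)}\leq C(1+\abs t)^C\abs{v(0)}$ for all $t\in\R$, with a uniform constant.

For stationary $P$, let $\hat P(\sigma):=e^{i\sigma t}Pe^{-i\sigma t}$ act on sections over $X$.
A \emph{generalised mode} is a finite sum of terms $t^ne^{-i\sigma t}v_{n,\sigma}$, with $v_{n,\sigma}$ smooth and stationary.
Let $\Res(P;\beta_1,\beta_2)$ be the space of generalised modes in the kernel of $P$ whose frequencies satisfy $-\beta_2<\Im\sigma<-\beta_1$.

\begin{thm}[Vasy, Dyatlov, Hintz, Hintz--Vasy]\label{thm: linear}
Let $P$ be a stationary wave operator for a model metric, with polynomial transport, and let $0<\bar\alpha<\nu/2$.
Let $P^{(j)}$ be stationary wave operators, for model metrics or KNdS metrics, whose coefficients converge smoothly to those of $P$.
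Then there are $s_0\geq2$, $R$ and $j_0$ such that the following holds for $P$, and for each $P^{(j)}$ with $j\geq j_0$, whenever $s\geq s_0$ and $-\bar\alpha\leq\Im\sigma\leq0$.
\begin{enumerate}
	\item[(a)] The operators $\hat P(\sigma):\{v\in H^s(X):\hat P(0)v\in H^{s-1}(X)\}\to H^{s-1}(X)$ are Fredholm, with meromorphic inverse. The poles, called resonances, do not depend on $s$, and the singular parts have finite dimensional smooth range. For $\abs{\Re\sigma}\leq R$, we have
	\[
		\norm v_{H^s}\leq C_s\big(\|\hat P(\sigma)v\|_{H^{s-1}}+\norm v_{L^2}\big),
	\]
	with $C_s$ independent of $j$.
	\item[(b)] For $\abs{\Re\sigma}\geq R$, the operator $\hat P(\sigma)$ is invertible, and the norm of its inverse is polynomially bounded in $\abs\sigma$.
\end{enumerate}
Moreover:
\begin{enumerate}
	\item[(c)] Let $0<\beta_1<\beta_2\leq\bar\alpha$, and assume that $P$ has no resonance with $\Im\sigma\in\{-\beta_1,-\beta_2\}$. Then, for large $j$, the spaces $\Res(P^{(j)};\beta_1,\beta_2)$ have bases which converge in $C^\infty_{\mathrm{loc}}$ to a basis of the finite dimensional space $\Res(P;\beta_1,\beta_2)$.
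\end{enumerate}
\end{thm}

\noindent
Let us say where this is proven and why the hypotheses of those papers hold.
Part (a) is the Fredholm theory of \cite[Sec.\ 2]{Vas13}. It uses the simple zeros of $f$, the spacelike boundaries and the timelike covector $dt$.
Part (b) combines this with the estimate at normally hyperbolic trapping, which is due to \cite{WZ11} and, with the width $\nu/2$, to \cite[Thm.\ 1]{Dya16}.
For vector bundles, see \cite[Sec.\ 4--5]{HV16} and \cite[Sec.\ 2]{Hin17}.
The required dynamics were described after Definition \ref{def: model}.
One also needs the skew-adjoint part of $P$ to be small at the trapped set, and by \cite[Sec.\ 3]{Hin17} one may measure this with a fibre metric depending on the point in phase space.
Polynomial transport provides such a metric. For any $a>0$ and large $T$, the squared norm $\int_{-T}^Te^{-a\abs t}\abs{v(t)}^2dt$ has logarithmic derivative of size at most $2a$ along $P$-parallel sections.
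The uniformity in $j$ and part (c) are the perturbation theory of \cite[Sec.\ 2.7]{Vas13} and \cite[Sec.\ 5.1]{HV18}, which is applied to KNdS in \cite{Hin18}.

\subsection{The master equations}

Let $\hat g$ be the $(t,r)$-part of \eqref{eq: RNdS}.
In this subsection, $\dv$, $\grad$, $\tr$, $\Hess$ and $\square:=\dv\grad$ refer to $\hat g$.
For $\ell\geq1$, put $\lambda:=\ell(\ell+1)$, and let $c$ be a root of
\begin{equation}\label{eq: c}
	(\lambda-2)c^2-6\mass c-4Q^2=0 .
\end{equation}
There is one root if $\ell=1$, and there are two distinct real roots if $\ell\geq2$.
In all cases $6\mass c+4Q^2\geq0$, and for $\ell\geq2$ we have $4c^2\leq6\mass c+4Q^2$.
By \eqref{eq: limits}, it follows that
\begin{equation}\label{eq: c bound}
	-2/3\leq c\leq2
\end{equation}
for small $\delta$, uniformly in $\ell$. Define
\begin{equation}\label{eq: W}
	W^+:=\frac{\lambda+cf'-2cf/(r+c)}{r(r+c)},\qquad W^-:=\frac{\lambda-cf'+2cf/r}{r(r+c)} .
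\end{equation}

\begin{prop}\label{prop: master}
Let $\sigma\neq0$. Assume that none of the equations $\square\Psi=W^\pm\Psi$ has a non-zero solution $e^{-i\sigma t}\Psi_0(r)$ with $\Psi_0\in C^\infty([r_1,r_2])$.
Then every mode solution of frequency $\sigma$ which involves only finitely many spherical harmonics is pure gauge.
\end{prop}

These equations are classical \cite{Zer74, Mon75, MM90, KI04}.
We include a derivation, since we need all gauge transformations to be smooth across the horizons also when $\Im\sigma<0$.
The closed one-form used below is adapted from \cite{GS79, ST01}.

\begin{proof}
The linearised equations commute with rotations, and with the antipodal map composed with $A\mapsto-A$.
We may thus fix a spherical harmonic $Y$ of degree $\ell$ and a parity.
Note that a closed one-form $a$ of frequency $\sigma$ is the differential of the smooth function $a(\p_t)/(-i\sigma)$.

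\emph{The case $\ell=0$.}
Here $A$ is a one-form on the $(t,r)$-plane.
Maxwell's equation says that $r^2{*dA}$ is constant, hence zero. So $A$ is exact.
For a spherically symmetric metric with area radius $R$, define the vector field $\mathbf k$ on the plane by $\iota_{\mathbf k}\vol=dR$.
Then $\mathbf kR=0$, and $\cL_{\mathbf k}g$ is linear in the trace-free part of $\Hess R$, which vanishes by Einstein's equation.
On the background, $\mathbf k=\p_t$.
Linearising gives $-i\sigma\dot g+\cL_{\dot{\mathbf k}}g=0$.
Since $\iota_{\dot{\mathbf k}}F=0$, the mode is pure gauge.

\emph{Odd parity, $\ell\geq1$.}
Define the vector field $\Theta$ on $S^2$ by $\iota_\Theta\vol_\Omega=dY$, and put $\Theta^\flat:=\Omega(\Theta,\cdot)$. For functions $\xi,\chi$ on the plane, we have
\begin{equation}\label{eq: odd gauge}
	D(\xi\Theta,\chi Y)=\big(2r^2d\xi\,\Theta^\flat+r^2\xi\cL_\Theta\Omega,\ Yd\chi+(Q\xi+\chi)dY\big).
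\end{equation}
After subtracting such a term, $\dot g=2r^2\varrho\,\Theta^\flat$ and $A=Ya$, with one-forms $\varrho,a$ on the plane.
Write $d\varrho=r^{-4}\phi\,\vol$ and $da=r^{-2}\psi\,\vol$.
The mixed components of Einstein's equation and the plane components of Maxwell's equation are
\begin{equation}\label{eq: odd}
	\iota_{\grad\phi}\vol=(\lambda-2)r^2\varrho+4Q(a+Q\varrho),\qquad \iota_{\grad\psi}\vol=\lambda(a+Q\varrho).
\end{equation}
Define $\zeta$ by $r\zeta=\phi-4Q\psi/\lambda$, so that $r^{-2}\iota_{\grad(r\zeta)}\vol=(\lambda-2)\varrho$.
Apply $d$ to this and to the second equation in \eqref{eq: odd}, and use $2f-rf'=2-6\mass/r+4Q^2/r^2$. This gives
\[
	\square\begin{pmatrix}\zeta\\\psi\end{pmatrix}
	=\left[\frac\lambda{r^2}+\frac{4Q^2}{r^4}-\frac1{r^3}\begin{pmatrix}6\mass&-4Q(\lambda-2)/\lambda\\-\lambda Q&0\end{pmatrix}\right]\begin{pmatrix}\zeta\\\psi\end{pmatrix}.
\]
By \eqref{eq: c}, we have $W^-=\lambda/r^2+4Q^2/r^4-(\lambda-2)c/r^3$.
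If $\ell\geq2$, the constant matrix has the two distinct eigenvalues $(\lambda-2)c$.
The hypothesis gives $\zeta=\psi=0$, and \eqref{eq: odd} gives $\varrho=a=0$.
If $\ell=1$, then $r\zeta$ is constant, hence zero.
So $\square\psi=W^-\psi$, and $\psi=\phi=0$.
Thus $\varrho=d\xi$ and $a=-Q\,d\xi$, which is \eqref{eq: odd gauge} with $\chi=-Q\xi$.

\emph{Even parity, $\ell\geq1$.}
Now $A$ is a function on the plane times $\iota_{\grad_\Omega Y}\vol_\Omega$.
Since $Q\neq0$, a gauge vector field proportional to $\grad_\Omega Y$ removes $A$.
A gauge vector field tangent to the plane then removes the mixed components of $\dot g$, and leaves $A=0$. Both steps are algebraic.
We are left with
\[
	\dot g=Y\,\mathsf p+r^2\big(KY\,\Omega+G_0\,(\Hess_\Omega Y+\tfrac\lambda2Y\Omega)\big),
\]
where $\mathsf p$ is a symmetric tensor and $K,G_0$ are functions on the plane. For $\ell=1$ the last term is absent.
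Put $G:=(\lambda-2)G_0/2$, which is zero for $\ell=1$.

Maxwell's equation reduces to $\tr\mathsf p=2K$.
We write $K=rJ$ and $\mathsf p=\mathsf q+K\hat g$, with $\mathsf q$ trace-free.
In this gauge, $\mathcal T$ stays block diagonal and pure trace in each block.
So the mixed components of the Ricci tensor, and the trace-free parts of its two blocks, vanish to first order.
The mixed components give $\dv\mathsf p-d\tr\mathsf p+r^{-1}\tr\mathsf p\,dr-dK-dG=0$, and for $\ell\geq2$ the angular block gives $\dv(r^2dG_0)+\tr\mathsf p=0$.
Put $\p_*:=\grad r$, $e_\pm:=\p_*\pm\p_t$ and $\mathsf q_\pm:=\mathsf q(e_\pm,e_\pm)$. The three equations become
\begin{align}
	\dv\mathsf q&=2r\,dJ+dG,\label{eq: even1}\\
	\square(rG)&=f'G-(\lambda-2)J,\label{eq: even2}\\
	r\Hess(rJ)(e_\pm,e_\pm)&=\Big(\pm\p_t+\frac\lambda{2r}\Big)\mathsf q_\pm .\label{eq: even3}
\end{align}
We compute where $f\neq0$. The resulting identities between smooth functions then hold everywhere.
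The null fields $e_\pm$ commute and satisfy
\[
	e_\pm r=f,\qquad \n_{e_\pm}e_\pm=f'e_\pm,\qquad e_+e_-=f\square,\qquad 2f\dv\mathsf q(e_\pm)=e_\mp\mathsf q_\pm .
\]
By \eqref{eq: even1}, the smooth one-form $\mathsf q(\p_*,\cdot)-r^2dJ+G\,dr$ is closed. It therefore equals $d\zeta$ for a smooth mode $\zeta$, that is,
\begin{equation}\label{eq: q}
	\mathsf q_\pm=2\big(e_\pm\zeta+r^2e_\pm J-fG\big).
\end{equation}
Put
\[
	H:=\lambda r+r^2f'-2rf=(\lambda-2)r+6\mass-4Q^2/r,
\]
which is positive for $r\geq r_-$ by \eqref{eq: limits}.
Inserting \eqref{eq: q} in \eqref{eq: even1} and \eqref{eq: even3} gives
\begin{align}
	\square\zeta+r^2\square J&=f'G+2\p_*G,\label{eq: even4}\\
	r^2f\square J-He_\pm J&=(\pm2\p_t+\lambda/r)(e_\pm\zeta-fG).\label{eq: even5}
\end{align}
Subtract the two equations \eqref{eq: even5} from each other and divide by $\sigma$. The result is
\begin{equation}\label{eq: J}
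	HJ=-2\p_*\zeta-\lambda\zeta/r+2fG .
\end{equation}
Add $\p_*$ of \eqref{eq: J} to the mean of the two equations \eqref{eq: even5}, and eliminate $\square J$ by \eqref{eq: even4}. The result is
\begin{equation}\label{eq: zeta}
	\square\zeta=\lambda\zeta/r^2-H'J-(\lambda/r-f')G .
\end{equation}
Now put $\mathsf a:=r/(r+c)$ and $\Psi:=rG-\mathsf a\zeta$.
By \eqref{eq: even2}, \eqref{eq: zeta} and \eqref{eq: J},
\begin{align*}
	\square\Psi&=\big((\mathsf aH)'-(\lambda-2)\big)J+\big(f'+\mathsf a(\lambda/r-f')-2f\mathsf a'\big)G\\*
	&\quad-\big(\lambda\mathsf a/r^2-\lambda\mathsf a'/r+(f\mathsf a')'\big)\zeta .
\end{align*}
By \eqref{eq: c}, we have $\mathsf aH=(\lambda-2)r-4Q^2/c$, so the first bracket vanishes.
Since $\mathsf a'=c/(r+c)^2$, the other two brackets equal $rW^+$ and $\mathsf aW^+$.
Hence $\square\Psi=W^+\Psi$, and $\Psi=0$ by hypothesis.
Using both roots $c$ if $\ell\geq2$, and $G=0$ if $\ell=1$, we get $G=\zeta=0$.
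Then $J=0$ by \eqref{eq: J} and $\mathsf q=0$ by \eqref{eq: q}.
\end{proof}

\subsection{Absence of slowly damped modes}

\begin{proof}[Proof of Theorem \ref{mainthm3}]
Fix $\eta$ and suppose that the theorem fails for a sequence $\delta\to0$. We suppress the index of the sequence.
By Proposition \ref{prop: master}, for each $\delta$ there are a potential $W$ from \eqref{eq: W} and a smooth mode $\Psi\neq0$ with $\square\Psi=W\Psi$ and $-\delta^2/9\leq\Im\sigma<0$.
The degree $\ell$ may vary along the sequence.

We use the coordinate $z=(r-1)/\delta$.
The radial equation is regular on $(r_-,\infty)$ except at $r_+$ and $r_c$, so $\Psi$ is defined and non-zero on $[-\eta/2,2]$.
Changing $t$ by a smooth function of $r$, we may take $\theta=2z-1$.
With $\tilde t:=\delta^2t$, we have
\[
	\delta\,\hat g=-f_\delta\,d\tilde t^2-2\theta\,d\tilde t\,dz+\frac{1-\theta^2}{f_\delta}\,dz^2=:\hat g_\delta,
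	\qquad \square_{\hat g_\delta}\Psi=\delta^{-1}W\Psi .
\]
The frequency of $\Psi$ with respect to $\tilde t$ is $\tilde\sigma=\sigma/\delta^2$, so $-1/9\leq\Im\tilde\sigma<0$.

The functions $f$ and $f'$ are $O(\delta^2)$, together with all their $z$-derivatives.
By \eqref{eq: c bound} and \eqref{eq: W}, we therefore have
\[
	W|_{z=0}\geq\tfrac12,\qquad W/W|_{z=0}\to1\ \text{ in }C^\infty([-\eta/2,2]),
\]
\emph{uniformly in $\ell$}.
Let $n$ be the largest integer with $n(n+1)\leq\delta^{-1}W|_{z=0}$, and define $\rho(z)>0$ by
\[
	n(n+1)\rho^{-2}=\delta^{-1}W .
\]
Then $n\to\infty$ and $\rho\to1$ smoothly.
If $Y_n$ is a spherical harmonic of degree $n$, then $v:=\Psi Y_n$ satisfies
\[
	P^{(\delta)}v=0,\qquad P^{(\delta)}:=-\square_{\hat g_\delta}-\rho^{-2}\dv_\Omega\grad_\Omega .
\]
This is a wave operator for the model metric $\hat g_\delta+\rho^2\Omega$.
By \eqref{eq: f0}, it converges to the scalar operator $\n^*\n$ of the model metric $\hat g_0+\Omega$, for which $\nu=\nu_0>1/4$.
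So Theorem \ref{thm: linear} applies with $\bar\alpha=1/9$.
Part (b) shows that $\abs{\Re\tilde\sigma}\leq R$.
Part (a) then shows that $\norm v_{H^2}\leq C\norm v_{L^2}$ at $\tilde t=0$, with $C$ independent of $\delta$.
This is impossible, since $n\to\infty$.
\end{proof}

\section{Proof of fast decay for the non-linear equations}\label{sec: decay}

In this section we prove Theorem \ref{mainthm4}.
The final black hole rotates in general, so we first transfer Theorem \ref{mainthm3} to KNdS by counting dimensions.
We then improve the decay in finitely many steps, each of which removes some gauge modes by a diffeomorphism.

\subsection{The gauge fixed operators}

Consider a solution $(g,F)$ of \eqref{eq: EM}, and write $\bar{\dot g}:=\dot g-\frac12g\tr_g\dot g$.
On perturbations $(\dot g,A)$ and on gauge parameters $(\xi,\chi)$, we use the indefinite fibre metrics
\[
	\tfrac12g(\dot g,\bar{\dot g})+4g(A,A)\qquad\text{and}\qquad g(\xi,\xi)+4\chi^2 .
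\]
Let $E$ be the linearisation of $\big(2(\Ric-\Lambda g-2\mathcal T),\,-\n^\mu F_{\mu\nu}\big)$.
Up to sign, it is the Hessian of the action $\int(\mathrm{Scal}-2\Lambda-F_{\mu\nu}F^{\mu\nu})$, so it is formally self-adjoint.
By gauge invariance, $ED=0$. The formal adjoint of \eqref{eq: D} is
\[
	D^*(\dot g,A)=\big(-\n^\mu\bar{\dot g}_{\mu\nu}+4F_{\nu\mu}A^\mu,\ -\n^\mu A_\mu\big).
\]
The operators
\[
	P_0:=D^*D,\qquad P_1:=E+DD^*
\]
are formally self-adjoint wave operators, and $P_1D=DP_0$.

\begin{lemma}\label{le: transport}
On RNdS, the operators $P_0$ and $P_1$ have polynomial transport.
\end{lemma}

\begin{proof}
Normalise the trapped geodesics by $dt(\dot\gamma)=1$. Modulo time translations, their tangent vectors form a compact set.
By Duhamel's formula, it suffices to find an invariant filtration by smooth subbundles over this set, such that transport is uniformly bounded on each successive quotient.

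By self-adjointness, transport preserves the fibre metrics.
For $P_0$, we have
\[
	B(g(\dot\gamma,\cdot)\otimes(\xi,\chi))=\big(4\chi F(\cdot,\dot\gamma)^\sharp,\ -F(\xi,\dot\gamma)\big),
\]
so the null section $(\dot\gamma,0)$ is $P_0$-parallel.
Its span and its orthogonal complement form an invariant filtration.
Transport is trivial on the first quotient and, by duality, on the last.
On the middle quotient the fibre metric is positive definite, so transport is bounded there.

For $P_1$, apply the identity $P_1D=DP_0$ to $e^{i\varsigma\phi}(\xi,\chi)$, where $\phi$ is a local solution of the eikonal equation with gradient $\dot\gamma$ along $\gamma$, and compare the terms of order $\varsigma^2$.
This shows that the injective map
\[
	(\xi,\chi)\mapsto\big(\dot\gamma^\flat\otimes\xi^\flat+\xi^\flat\otimes\dot\gamma^\flat,\ \chi\dot\gamma^\flat\big)
\]
takes $P_0$-parallel sections to $P_1$-parallel sections.
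Its image $\mathcal G$ is totally null, so $\mathcal G\subset\mathcal G^\perp$ is an invariant filtration.
On $\mathcal G$ the transport is that of $P_0$, and on the quotient by $\mathcal G^\perp$ it is the dual one.
Finally, $\mathcal G^\perp/\mathcal G$ consists of the trace-free symmetric tensors and the covectors on $\dot\gamma^\perp/\R\dot\gamma$.
The fibre metric is positive definite there.
\end{proof}

\subsection{The spectral gap for slow rotation}

Put $\alpha:=\delta^2/10$ and $\bar\alpha:=\delta^2/9$.
By \eqref{eq: nu} and Lemma \ref{le: transport}, Theorem \ref{thm: linear} applies to $P_0$ and $P_1$ at $b_0$ and along any sequence $b\to b_0$.
In particular, parts (a) and (b) hold for all $b$ near $b_0$.
We may assume that $\alpha_0<\alpha$ in Theorem \ref{thm: Hintz}.
Choose $\alpha_1\in(0,\alpha_0/2)$ and $\alpha_2\in(\alpha,\bar\alpha)$ such that, at $b_0$, neither operator has a resonance with $\Im\sigma\in\{-\alpha_1,-\alpha_2\}$.

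\begin{lemma}\label{le: exact}
For $b$ near $b_0$, every $v\in\Res(P_1;\alpha_1,\alpha_2)$ with $D^*v=0$ lies in $D\Res(P_0;\alpha_1,\alpha_2)$.
\end{lemma}

\begin{proof}
Abbreviate the two spaces by $R_0(b)$ and $R_1(b)$.
Since $P_1D=DP_0$ and $D^*D=P_0$, the operator $D$ maps $R_0(b)$ into $R_1(b)\cap\ker D^*$. Therefore
\begin{equation}\label{eq: rank}
	\operatorname{rank}D|_{R_0(b)}+\operatorname{rank}D^*|_{R_1(b)}\leq\dim R_1(b),
\end{equation}
and the claim is that equality holds.

Let first $b=b_0$.
The space $R_1(b_0)$ is finite dimensional and invariant under rotations, so it involves only finitely many spherical harmonics.
If $v\in R_1(b_0)$ and $D^*v=0$, then $Ev=0$.
Let $t^ne^{-i\sigma t}v_n$ be the term of highest degree with frequency $\sigma$ in $v$.
Then $e^{-i\sigma t}v_n$ is a mode solution, which equals $D(\xi,\chi)$ by Theorem \ref{mainthm3}.
Subtracting $D(t^n\xi,t^n\chi)$ from $v$ lowers the degree and preserves $Ev=0$.
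By induction, $v=D\Xi$ for a generalised mode $\Xi$ with the same frequencies.
Since $P_0\Xi=D^*v=0$, we have $\Xi\in R_0(b_0)$. So equality holds in \eqref{eq: rank} at $b_0$.

By Theorem \ref{thm: linear}(c), the right hand side of \eqref{eq: rank} is constant near $b_0$, and both ranks are lower semicontinuous at $b_0$. Hence equality persists.
\end{proof}

\subsection{Improving the decay}

\begin{lemma}\label{le: expansion}
Let $b$ be near $b_0$ and $P\in\{P_0,P_1\}$. Let $0<\beta_1<\beta_2<\bar\alpha$, and assume that no resonance has $\Im\sigma\in\{-\beta_1,-\beta_2\}$.
\begin{enumerate}
	\item If $\mathcal F=O(e^{-\beta t})$ with $\beta>\beta_1$, then there is $v=O(e^{-\beta_1t})$ with $Pv=\mathcal F$ for large $t$.
	\item If $v=O(e^{-\beta t})$ and $Pv=O(e^{-\beta't})$, with $\beta>\beta_1$ and $\beta'>\beta_2$, then $v=v_0+O(e^{-\beta_2t})$ for some $v_0\in\Res(P;\beta_1,\beta_2)$.
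\end{enumerate}
\end{lemma}

\begin{proof}
Cut off $\mathcal F$ to large $t$.
Its Fourier transform $\hat{\mathcal F}(\sigma)=\int e^{i\sigma t}\mathcal F\,dt$ is holomorphic for $\Im\sigma>-\beta$, and rapidly decreasing in $\Re\sigma$ in every $H^s(X)$.
By Theorem \ref{thm: linear}(b), the integral
\[
	v=\frac1{2\pi}\int_{\Im\sigma=-\beta_1}e^{-i\sigma t}\hat P(\sigma)^{-1}\hat{\mathcal F}(\sigma)\,d\sigma
\]
converges with all derivatives, which proves (1).
For (2), cut off $v$ and put $\mathcal F:=Pv$. The same formula then holds.
Move the contour to $\Im\sigma=-\beta_2$. The finitely many residues give $v_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm4}]
Choose $n$ with $(3/2)^n\alpha_0\geq\alpha$, and hypersurfaces $X=X_0\supset X_1\supset\dots\supset X_n=X'$ of the same form as $X$, each in the interior of the preceding one.
These choices do not depend on the data.
Take the data so close to those of $b_0$ that the final parameter $b$ is covered by Lemma \ref{le: exact} and Lemma \ref{le: expansion} on each $X_i$.
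From now on, all linear operators are those of $(g_b,F_b)$.

Suppose that a solution satisfies $(g,F)=(g_b,F_b)+O(e^{-\beta t})$ on $[T,\infty)\times X_i$, where $\alpha_0\leq\beta<\alpha$.
We show how to replace $\beta$ by $\beta^+:=\min(3\beta/2,\alpha)$ on $X_{i+1}$.
Define $A$ by \eqref{eq: potential} and put $u:=(g-g_b,A)=O(e^{-\beta t})$.
The field equations and Taylor's formula give
\[
	Eu=O(e^{-2\beta t}).
\]
Choose numbers
\[
	\tfrac34\beta<\beta_1<\beta_1'<\beta,\qquad \beta^+<\beta_2<\min(2\beta,\alpha_2),
\]
such that the corresponding lines contain no resonance of $P_0$ or $P_1$. Note that $\beta_1>\alpha_1$.

By Lemma \ref{le: expansion}(1), there is $\Xi_1=O(e^{-\beta_1't})$ with $P_0\Xi_1=D^*u$ for large $t$.
Then $v:=u-D\Xi_1$ satisfies $D^*v=0$ and $P_1v=Eu=O(e^{-2\beta t})$.
By Lemma \ref{le: expansion}(2),
\[
	v=v_0+O(e^{-\beta_2t}),\qquad v_0\in\Res(P_1;\beta_1,\beta_2).
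\]
Now $D^*v_0$ is a generalised mode with $\Im\sigma>-\beta_2$ which is $O(e^{-\beta_2t})$, so it vanishes.
By Lemma \ref{le: exact}, we have $v_0=D\Xi_2$.
Discarding the frequencies of $\Xi_2$ which do not occur in $v_0$, we get $\Xi_2=O(e^{-\beta_1t})$.
With $(\xi,\chi):=\Re(\Xi_1+\Xi_2)$, we have shown that
\[
	u=D(\xi,\chi)+O(e^{-\beta_2t}),\qquad (\xi,\chi)=O(e^{-\beta_1t}).
\]
Let $\Phi_i$ be the time one flow of $-\xi$. It is defined on $[T',\infty)\times X_{i+1}$ for large $T'$, and
\begin{align*}
	\Phi_i^*g-g_b&=g-g_b-\cL_\xi g_b+O(e^{-2\beta_1t}),\\
	\Phi_i^*F-F_b&=d(A-\iota_\xi F_b-d\chi)+O(e^{-2\beta_1t}).
\end{align*}
Both expressions are $O(e^{-\beta^+t})$, since $2\beta_1>3\beta/2$ and $\beta_2>\beta^+$.

Starting from Theorem \ref{thm: Hintz}, we reach the rate $\alpha$ after at most $n$ steps. We let $\Phi$ be the composition of the maps $\Phi_i$.
\end{proof}

\section{Proof of the stability of the Cauchy horizon}\label{sec: final}

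\begin{proof}[Proof of Theorem \ref{mainthm1}]
By scaling, it suffices to treat one value of $\Lambda$, which may depend on $k$.
Choose $\eta\leq\eta_0$ with $10\eta N(k)<1$, then $\delta$ as in Assumption \ref{as: parameters}, and then $X$ and $s$ as in Theorem \ref{thm: Hintz}.
Fix $X'$ as in Theorem \ref{mainthm4} and $r_0\in(r_1',r_+)$.
Let $\varepsilon$ be so small that Theorem \ref{mainthm4} applies, and that the final black hole $b$ is subextremal, has $r_0$ in its interior and satisfies \eqref{eq: kappa}. Then
\[
	\alpha=\delta^2/10>N(k)\kappa .
\]
Decreasing $\varepsilon$, we may assume that $g$ is uniformly as close to $g_{b_0}$ as we like on $[0,\infty)\times X$.
Then $t$ increases along future directed causal curves, and such curves cannot enter this region through $r=r_1$ or $r=r_2$.
Its part $\{r_1<r<r_2\}$ is therefore the future half of a development of the interior of $X$.
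By Remark \ref{rmk: embedding}, it is a causally convex subset of $M$.

We apply Theorem \ref{mainthm2} in the coordinates given by $\Phi$.
It remains to check the two conditions on $S=\Phi(\{r=r_0,\ t>T\})$ for large $T$.
This hypersurface lies in a graph $\{r=r_0+\varphi(t,\omega)\}$, where $\varphi$ decays exponentially.
Near the graph, $r-\varphi$ has timelike gradient and decreases to the future.
A future directed causal curve in $[0,\infty)\times X$ which starts on $S$ can thus never return to it.
By causal convexity, $S$ is acausal in $M$.

In RNdS, each point with $r$ near $r_0$ is joined to $\{r=r_p\}$ by a past directed timelike curve along which $t$ changes by a bounded amount.
Continue along $-\p_t$ down to $t=0$.
These curves remain uniformly timelike for $g$.
Hence the Lorentzian distance from $\Sigma$ to $\Phi(t,r_0,\omega)$ tends to infinity with $t$, uniformly in $\omega$.
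This distance is bounded on compact subsets of $M$, so the points of $S$ leave every compact set.
Theorem \ref{mainthm2} now gives two incompatible $C^k$ extensions.
\end{proof}

\end{sloppypar}
\end{document}
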